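\documentclass[10pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\nab}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\ka}{\kappa}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\SM}{\mathcal S}
\newcommand{\xx}{\mathbf x}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

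\begin{document}
\title{\bf Well-posedness, Ill-posedness and Low Mach Number Limit of Ideal MHD Equations with a Perfectly Conducting Boundary Crossed by the Magnetic Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the non-isentropic ideal magnetohydrodynamic (MHD) equations in a bounded three-dimensional domain with a perfectly conducting wall, when the normal component of the magnetic field changes sign. On a connected wall this happens unless the field is everywhere tangential, and the boundary is then characteristic of non-constant multiplicity. We show that solvability is decided by the way field lines touch the wall. If every tangent field line bends out of the domain, all smooth compatible data have a unique local solution that is smooth up to the boundary. For well-prepared data the lifespan and all estimates are uniform in the Mach number, and the solutions converge to an incompressible flow. If one tangent field line bends into the domain, a generic compatible perturbation of the data has no smooth solution on any time interval. The two cases cover an open dense set of magnetic fields. The existence proof splits the linearized system at the tangency curve into transport equations along field lines and one complex elliptic equation, whose coupling is controlled by a Rellich identity.
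\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Om\subset\mathbb R^3$ be a smooth bounded connected domain with boundary $\Sigma$ and unit normal $n$. We consider the ideal MHD equations
\begin{equation}\label{MHD}
\begin{cases}
\eps^2\rho^{-1}\rho_p\,D_t\pi+\dv u=0,\\
\rho D_tu+\nab\big(\pi+\tfrac12|B|^2\big)=B\cdot\nab B+\rho\,\mathbf f,\\
D_tB=B\cdot\nab u-B\dv u,\qquad \dv B=0,\\
D_tS=0
\end{cases}
\qquad\text{in }[0,T]\times\Om .
\end{equation}
Here $u$ is the velocity, $B$ the magnetic field, $S$ the entropy, $D_t=\p_t+u\cdot\nab$, and $\mathbf f$ is a given smooth force, possibly zero. The pressure is $p=1+\eps^2\pi$, where $\eps\in[0,1]$ is the Mach number. The density $\rho=\rho(p,S)$ is smooth, with $\rho>0$ and $\rho_p>0$ for $p>0$. For $\eps=0$, \eqref{MHD} is the inhomogeneous incompressible system.

We prescribe smooth initial data $(u_0,\pi_0,B_0,S_0)$ with $\dv B_0=0$ and $1+\eps^2\pi_0>0$. On a rigid perfect conductor the normal velocity and the tangential electric field vanish:
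\begin{equation}\label{wall}
u\cdot n=0,\qquad n\times(u\times B)=0\qquad\text{on }[0,T]\times\Sigma .
\end{equation}
Since $\p_tB=\curl(u\times B)$, this implies $B\cdot n=B_0\cdot n$ on $\Sigma$. Hence \eqref{wall} says that $u\cdot n=0$ and $(B_0\cdot n)u=0$. When $B_0\cdot n\ne0$ on a dense subset of $\Sigma$, it reduces to $u=0$, the \emph{line-tied} condition of solar physics.

The data are \emph{compatible} if they are the initial value of a formal power series in $t$, with smooth coefficients, that solves \eqref{MHD}--\eqref{wall}. For $\eps>0$ the coefficients are computed from the equations, and these are the usual compatibility conditions of all orders.

The energy method applies to the difference of two $C^1$ solutions with the same $\eps$ and the same $B_0\cdot n$, because the boundary terms contain a factor $(u-u')\cdot n$ or $(B_0\cdot n)(u-u')$. Thus
\begin{equation}\label{uniq}
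\|(u-u',\,\eps\pi-\eps\pi',\,B-B',\,S-S')(t)\|_{L^2}\le C\,\|(u-u',\,\eps\pi-\eps\pi',\,B-B',\,S-S')(0)\|_{L^2}.
\end{equation}
In particular solutions are unique, up to adding a function of $t$ to $\pi$ when $\eps=0$. The question is existence.

\subsection{An overview of previous results}

The low Mach number limit of the Euler equations was justified by Klainerman--Majda \cite{KM} and Schochet \cite{Sch} for well-prepared data. Non-isentropic flows with general data were treated by M\'etivier--Schochet \cite{MS} and Alazard \cite{Ala}. For ideal MHD with a wall, both existence and singular limits depend on the direction of the field. Two cases have been developed, following Yanagisawa--Matsumura \cite{YM}.

\begin{center}
\begin{tabular}{|c|c|c|}
\hline
Field on the wall & Local existence & Singular limits\\ \hline
$B\cdot n\equiv0$ & Yanagisawa--Matsumura \cite{YM}, & Wang--Zhang \cite{WZ}, Secchi \cite{Se24a},\\
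 & Secchi \cite{Se95} & Ju--Wang--Zhang \cite{JWZ}\\ \hline
$B\cdot n$ nowhere zero & Yanagisawa \cite{Ya}, & Ju--Schochet--Xu \cite{JSX},\\
 & Yanagisawa--Matsumura \cite{YM} & Jiang--Ju--Xu \cite{JJX}\\ \hline
\end{tabular}

\smallskip
Table 1: The two cases in which the boundary has constant multiplicity.
\end{center}

In the tangential case normal derivatives are lost (Ohno--Shirota \cite{OS}), and one works in the anisotropic spaces of Chen \cite{Chen}. Our starting point \cite{JWZ} establishes the low Mach number limit in this case for non-isentropic flows with general data in a half-space.

The transversal case cannot occur in a bounded domain with connected boundary, because $\int_\Sigma B\cdot n=0$. So Table 1 covers no flow in a ball or a solid torus whose field crosses the wall, not even a small perturbation of a uniform field. If $B\cdot n$ changes sign, the rank of the boundary matrix drops from six to two along the zero set. Linear symmetric systems with such non-uniformly characteristic boundaries were studied by Rauch \cite{Ra94}, Secchi \cite{Se98} and Nishitani--Takayama \cite{NT} under structural hypotheses. The closest nonlinear result is due to Secchi \cite{Se24b}, who treats by reflection a quarter space with a tangential field on one face and a transversal field on the other. He also records that a general regularity theory is not available. We know of no existence theorem for classical solutions when $B\cdot n$ changes sign on a smooth wall.

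This paper settles the local solvability question for an open dense set of magnetic fields, and proves the low Mach number limit in the solvable case.

\subsection{The tangency curve and anisotropic norms}\label{sect norms}

Let $\phi$ be a defining function of $\Om$, positive inside. Set
\[
X=B_0\cdot\nab,\qquad \Gamma=\{\xx\in\Sigma:X\phi(\xx)=0\}.
\]
The sign of $X^2\phi$ on $\Gamma$ does not depend on the choice of $\phi$. We call
\begin{equation}\label{H}
X^2\phi<0\quad\text{on }\Gamma
\end{equation}
the \emph{arcade condition}. It means that the field lines near $\Gamma$ are short arches with both ends on the wall. A point of $\Gamma$ where $X^2\phi>0$ is a \emph{bald patch} \cite{TPD}. There a field line touches the wall from inside.

Assume \eqref{H}. By Lemma \ref{lem chart}, $\Gamma$ is a finite union of circles. Near each of them there are coordinates $(x,y,z)$, periodic in $z$, with
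\[
\phi=y-x^2,\qquad X=c\,\p_x,\quad c>0 .
\]
We treat all circles simultaneously. For a small $y_0>0$ let $\NN_j=\{x^2\le y<jy_0\}$, $1\le j\le6$. Let $\chi_j(y)$ equal $1$ on $\NN_j$ and have compact support in $\NN_{j+1}$, for $j\le5$. These cutoffs are smooth on $\bar\Om$ and satisfy $X\chi_j=0$. Put
\[
Z_0=\p_t,\qquad Z_1=\chi_4(x\p_x+2y\p_y),\qquad Z_2=\chi_5\p_z,\qquad \TT=\p_x+2x\p_y,\qquad \ell=\sqrt y\le1 .
\]
All four fields are tangent to the wall. The $Z_i$ commute with each other, and $[Z_i,X]$ is a smooth multiple of $X$.

On a fixed time interval $[0,T_0]$ define
\begin{equation}\label{norm}
\|f\|_s=\sum_{0\le l\le j,\ \ i+2j-l\le s}\|\ell^{\,l}\p_x^i\p_y^jf\|_{L^2([0,T_0]\times\NN_4)} .
\end{equation}
So $\p_x$, $\TT$ and $\ell\p_y$ count as one derivative, and $\p_y$ as two. Replacing $\p_x$ by $\TT$ gives an equivalent norm. Let $\|f\|_{s,\infty}$ be the same sum with supremum norms, plus the norm of $f$ in $L^\infty_tC^s(\bar\Om\setminus\NN_1)$. Leibniz' rule gives
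\begin{equation}\label{prod}
\|fg\|_s\lesssim\sum_{k\le s}\|f\|_{k,\infty}\|g\|_{s-k}.
\end{equation}
Finally, for a large parameter $\ka$, set
\[
\theta=\ka^3,\qquad [f]_{n,\ka}=\max_{|\alpha|+s\le n}\ka^{-|\alpha|}\theta^{-s}\|Z^\alpha f\|_{s,\infty}.
\]
These norms decrease as $\ka$ grows. Bounds for them are preserved by products and by composition with smooth functions. For any Cartesian or time derivative $\p$,
\begin{equation}\label{basic}
[\p f]_{n,\ka}\lesssim\ka^6[f]_{n+2,\ka},\qquad \|f\|_{C^k}\lesssim\ka^{6k}[f]_{2k,\ka},\qquad [f]_{n,\ka}\lesssim\max_{k\le n}\ka^{-k}\|f\|_{C^k}.
\end{equation}

\subsection{Main results}

\begin{thm}[\textbf{Well-posedness and uniform-in-$\eps$ estimates}]\label{thm1}
Let $B_0$ satisfy \eqref{H}.
\begin{enumerate}
\item For each $\eps\in[0,1]$ and all compatible data, there is $T>0$ such that \eqref{MHD}--\eqref{wall} has a solution in $C^\infty([0,T]\times\bar\Om)$. It is unique in the sense of \eqref{uniq}.
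\item Consider a family of Mach numbers and compatible data with the same $B_0$. Assume that $1+\eps^2\pi_0$ has a uniform positive lower bound and that each coefficient of the formal series is bounded in $C^\infty(\bar\Om)$ over the family. Then the solutions exist on a common interval $[0,T]$ and are bounded in $C^\infty([0,T]\times\bar\Om)$.
\end{enumerate}
\end{thm}

\begin{thm}[\textbf{The low Mach number limit}]\label{thm2}
In Theorem \ref{thm1}(2), let $\eps\to0$ and assume that $(u_0,S_0)$ converges in $L^2(\Om)$. Then $(u,B,S,\nab\pi)$ converges in $C^\infty([0,T]\times\bar\Om)$ to the solution of \eqref{MHD} with $\eps=0$, with the limiting initial data and with $u=0$ on $\Sigma$.
\end{thm}

Let $\mathfrak F$ be the Fr\'echet space of smooth vector fields on $\bar\Om$ that vanish to infinite order on $\Sigma$. For $\eps>0$, adding an element of $\mathfrak F$ to $u_0$ preserves compatibility.

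\begin{thm}[\textbf{Ill-posedness at a bald patch}]\label{thm3}
Let $\eps\in(0,1]$, and let $(u_0,\pi_0,B_0,S_0)$ be compatible data such that $B_0$ has a bald patch. For all $\mathbf v$ in a dense $G_\delta$ subset of $\mathfrak F$, problem \eqref{MHD}--\eqref{wall} with data $(u_0+\mathbf v,\pi_0,B_0,S_0)$ has no solution in $C^\infty([0,T]\times\bar\Om)$ for any $T>0$.
\end{thm}

\begin{rmk}[The dichotomy]
Both \eqref{H} and the presence of a bald patch are $C^1$-open conditions on $B_0$. Every other field has a point $\xx_0\in\Gamma$ with $X^2\phi=0$, and can be given a bald patch there by adding a small divergence-free affine field. If $B_0(\xx_0)\neq0$, add $\lambda\,\big((\xx-\xx_0)\cdot B_0(\xx_0)\big)\nab\phi(\xx_0)$ with $\lambda>0$. If $B_0(\xx_0)=0$, first add a small constant tangent vector of suitable sign. Thus the theorems cover an open dense set of fields. A nonzero uniform field satisfies \eqref{H} in a ball, and has bald patches on the inner equator of a spherical shell. That bald patches produce current sheets has long been argued in solar physics \cite{LW,TPD}.
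\end{rmk}

\begin{rmk}[Admissible data]
For fixed $\eps>0$ and $\mathbf f=0$, any data that agree near $\Sigma$ with a static equilibrium are compatible, whatever their size inside. The hypothesis of Theorem \ref{thm1}(2) says that the data are well prepared to all orders. It holds, for example, for a static equilibrium with arbitrary smooth entropy that is driven by a force $\mathbf f$ vanishing to infinite order at $t=0$.
\end{rmk}

\begin{rmk}[Scope]
We do not determine the minimal regularity of the data, and we do not treat degenerate tangencies. Nor do we treat the general data of \cite{JWZ} in the limit $\eps\to0$. There is an obstruction to doing so with uniform bounds. Since $u=0$ on $\Sigma$, the momentum equation forces $\nab(\eps\pi)=O(\eps)$ there as long as $B$ is bounded in $C^1$. This is an overdetermined boundary condition for a sound wave of amplitude one.
\end{rmk}

\subsection{Organization of the paper}
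Section \ref{sect strat} explains the ideas. Section \ref{sect lin} solves the linearized problem uniformly in $\eps$. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sect NM}, and Theorem \ref{thm3} in Section \ref{sect ill}. The appendix contains the auxiliary lemmas.

\subsection*{List of Notations}
\begin{itemize}
\item (Linear expressions) $\Lin(f_1,\dots,f_m)$ is a linear combination of the $f_i$ with variable coefficients and no derivatives.
\item (Averages) $\bar f$ is the mean over $\Om$. Near $\Gamma$, $\av f=\frac1{2\ell}\int_{-\ell}^{\ell}f\,dx$ is the mean along a field line. It commutes with the $Z_i$.
\item (Boundary norm) $|f|_s$ is the norm of $f|_{y=x^2}$ in $L^2_{t,z}H^s_x$.
\item (Causal functions) A smooth function is \emph{causal} if it remains smooth when extended by zero to $t<0$.
\end{itemize}

\section{Difficulties and strategies}\label{sect strat}

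\subsection{Loss of a fixed proportion of the derivatives}
The field line at height $y$ has length comparable to $\sqrt y$, so its Alfv\'en frequencies are unbounded as $y\to0$. Moreover, the solution of $\p_x^2\xi=F''(x)$ in $\{y>x^2\}$ with zero boundary values is $F(x)-F(\sqrt y)$ when $F$ is even. Hence $k$ derivatives in $y$ cost $2k$ derivatives in $x$. A loss of this kind is too large for the usual Nash--Moser theorem. In the norms $[\,\cdot\,]_{n,\ka}$ it becomes a fixed loss.

\subsection{Lagrangian coordinates and good unknowns}
The commutation of $D_t$ with $\rho^{-1}B\cdot\nab$, which is central in \cite{JWZ}, means that the field lines are fixed in Lagrangian coordinates. We linearize there, using the displacement as in Frieman--Rotenberg \cite{FR} and the good unknown of Alinhac \cite{Ali}. The energy then involves only the operators $X$ and $\dv$, which do not depend on the solution. This makes the $Z_i$ approximate symmetries of the linear system. The corresponding estimates follow the commutator method of Rauch \cite{Ra85}.

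\subsection{A transport--elliptic structure at the tangency curve}
Modulo $Z$-derivatives, the linear system consists of ordinary differential equations in $x$ and one complex elliptic equation for a combination $\zeta$ of the total pressure and one component of the magnetic field. The constants of integration of the former are line averages of $\zeta$, and they enter the boundary condition for $\zeta$. This coupling is of top order. However, the boundary condition carries a factor $x$, and a line average of $\zeta$ is determined by its boundary values. A Rellich identity links these facts and gains one derivative in \eqref{norm} at the cost of three $Z$-derivatives. This is why $\theta=\ka^3$.

\subsection{The obstruction at a bald patch}
A wave that travels along the touching field line must vanish at the point of contact. Waves on the neighbouring lines, which miss the wall, are not so constrained. For data concentrated near the touching lines, the fast waves are too weak to reconcile the two behaviours.

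\section{Uniform estimates for the linearized problem}\label{sect lin}

\subsection{Lagrangian formulation and linearization}

Let $\eta$ be the flow of $u$, let $\nab\eta$ be its Jacobian matrix, and put $J=\det\nab\eta$ and $\nab^\eta=(\nab\eta)^{-\mathrm T}\nab$. Write $\pi$ for $\pi\circ\eta$ and $\rho_0=\rho(1+\eps^2\pi_0,S_0)$. Then $S\circ\eta=S_0$, $\rho\circ\eta=\rho_0/J$ and $B\circ\eta=J^{-1}X\eta$. The function
\[
H=\eps^{-2}\Big(1-\frac{\rho_0}{\rho(1+\eps^2\pi,S_0)}\Big)
\]
extends smoothly to $\eps=0$, and $a:=\p_\pi H>0$. Extend $\mathbf f$ smoothly outside $\Om$. For $Y=(\eta,\pi)$ and $P=\pi+\frac12|J^{-1}X\eta|^2$ define
\begin{equation}\label{Phi}
\begin{aligned}
\Phi_1(Y)&=\rho_0\p_t^2\eta-X(J^{-1}X\eta)+J\nab^\eta P-\rho_0\,\mathbf f(t,\eta),\\
\Phi_2(Y)&=J-1+\eps^2H+(1-\eps^2)\bar H .
\end{aligned}
\end{equation}
If $\eta=\mathrm{id}$ on $\Sigma$, then $\bar J=1$. Hence $\Phi_2=0$ is equivalent to $\bar H=0$ together with the mass balance $J=1-\eps^2H$. The term $\bar H$ fixes the mean pressure uniformly in $\eps$.

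Put $\QQ\xi=\curl(\xi\times B_0)=X\xi-B_0\dv\xi-\xi\cdot\nab B_0$. Its formal adjoint is $\QQ^*\beta=B_0\times\curl\beta$.

\begin{lem}\label{lem linearize}
Let $J>0$ and $N=J^{-1}\nab\eta$. After a substitution $\dot\eta=N\xi$, $\dot\pi=\varpi+\Lin(\xi)$, the equations $N^{\mathrm T}\Phi_1'(Y)\dot Y=f$ and $\Phi_2'(Y)\dot Y=g$ become
\begin{equation}\label{L}
\begin{cases}
G\p_t^2\xi+\QQ^*\beta+\nab\varpi=\Lin(\xi,\p_t\xi,\beta,\dv\xi)+f,\\
M\beta=\QQ\xi,\\
\dv\xi+\eps^2\dot H+(1-\eps^2)\overline{\dot H}=g,\qquad \dot H=a\varpi+\Lin(\xi).
\end{cases}
\end{equation}
Here $G=\rho_0N^{\mathrm T}N$ and $M=J(N^{\mathrm T}N)^{-1}$. All coefficients are smooth functions of $(t,\xx)$ and of derivatives of $Y$ of order at most three.
\end{lem}

\begin{proof}
The Piola identity gives $\dot J=\dv\xi$. Define $\beta$ by the second equation. Since $B=J^{-1}X\eta=NB_0$, we have $\dot B=J^{-1}N\QQ\xi+\Lin(\xi)$, that is,
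\begin{equation}\label{Bdot}
N^{\mathrm T}\dot B=\beta+\Lin(\xi).
\end{equation}
As $X\xi=\Lin(\xi,\beta,\dv\xi)$, it follows that $N^{\mathrm T}X\dot B=X\beta+\Lin(\xi,\beta,\dv\xi)$. The variation of $\nab^\eta P$ is
\[
\nab^\eta(\dot P-\dot\eta\cdot\nab^\eta P)+(\dot\eta\cdot\nab^\eta)\nab^\eta P,
\]
and $N^{\mathrm T}J\nab^\eta=\nab$. By \eqref{Bdot}, $\dot P-\dot\eta\cdot\nab^\eta P=\dot\pi+B_0\cdot\beta+\Lin(\xi)$. We define $\varpi$ by setting this equal to $\varpi+B_0\cdot\beta$. It remains to use $\nab(B_0\cdot\beta)-X\beta=\QQ^*\beta+\Lin(\beta)$.
\end{proof}

\begin{prop}\label{prop lin}
Assume \eqref{H}. In \eqref{L}, let $G,M$ be symmetric and $G,M,a\ge c_0>0$. Let $f,g$ be causal. Suppose that $f$, $g$, the coefficients, and the first derivatives of the coefficients satisfy $[\,\cdot\,]_{n,\ka}\le A_n$ for all $n$. Then \eqref{L} has a smooth causal solution with $\xi|_\Sigma=0$ and
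\[
[(\xi,\varpi)]_{n,\ka}\le C_n\ka^{24}\qquad\text{for all }n.
\]
The constants depend only on $\Om,B_0,T_0,c_0$ and the sequence $(A_n)$. They do not depend on $\ka$ or on $\eps\in[0,1]$.
\end{prop}

The rest of this section proves the proposition. From now on a \emph{coefficient} is a function whose norms $[\,\cdot\,]_{n,\ka}$ are bounded by such constants. Until Section \ref{sect close} we assume $\eps>0$.

\subsection{Tangential energy estimates}

Add $-\nu\Delta\xi$, $0<\nu\le1$, to the left side of the first equation of \eqref{L}. For $\xi|_\Sigma=0$ the third equation is equivalent to
\begin{equation}\label{L3}
\dv\xi+\eps^2\dot H=g-\bar g+\eps^2\bar g,
\end{equation}
and it implies $\overline{\dot H}=\bar g$. Eliminating $\beta$ and $\varpi$ leaves a second-order hyperbolic system for $\xi$ with a symmetric coercive principal part and Dirichlet conditions. By the classical theory it has a smooth causal solution.

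Let $V_1^0,\dots,V_m^0$ generate the smooth vector fields on $\bar\Om$ that are tangent to $\Sigma$, and put $V_k=(1-\chi_1)V_k^0$. Away from $\Gamma$, the fields $X$ and $V_k^0$ generate all vector fields. Since $X\chi_1=0$, we obtain
\begin{equation}\label{comm}
[X,V_k]=\Lin(X,V_1,\dots,V_m),\qquad [X,Z_i]=\Lin(X),
\end{equation}
with fixed smooth coefficients. A \emph{word} $W$ is a product of the letters $Z_i$ and $V_k$. Its weight $\wt(W)$ is the product of a factor $\ka$ for each $Z_i$ and a factor $\theta$ for each $V_k$. Every coefficient $c$ satisfies $|Wc|\lesssim\wt(W)$.

\begin{lem}\label{lem energy}
Uniformly in $\nu$ and $\eps$, every word satisfies $\|W(\xi,\beta,\varpi)\|_{L^2([0,T_0]\times\Om)}\lesssim\ka^3\wt(W)$.
\end{lem}

\begin{proof}
\textbf{Step 1: Symmetric form.} Set
\[
\DD\xi=(\QQ\xi,\ \eps^{-1}\dv\xi,\ \sqrt\nu\,\nab\xi),\qquad \sigma=(\beta,\ -\eps\varpi,\ \sqrt\nu\,\nab\xi),\qquad U=(\xi,\p_t\xi,\sigma).
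\]
We use \eqref{L3} to eliminate $\dv\xi$ from the lower-order terms, and differentiate \eqref{L3} and $M\beta=\QQ\xi$ in time. This gives
\begin{equation}\label{sym}
A\p_tU+\mathcal LU=\Lin(U,f,g,\bar g,\p_t\bar g)-\eps^{-1}\p_t(g-\bar g)\,\mathbf e .
\end{equation}
Here $A=\mathrm{diag}(I,G,M,a,I)$, $\mathcal LU=(0,\DD^*\sigma,-\DD\p_t\xi)$, and $\mathbf e$ is the unit vector in the row of $-\eps\varpi$. We have $\int_\Om\mathcal LU\cdot U=0$ whenever the second component of $U$ lies in $H^1_0$.

\textbf{Step 2: Commutators.} For a spatial letter $V$ define the matrix $m_1$ by $m_1\xi=(\dv V)\xi-\xi\cdot\nab V$. Then $\dv\big((V+m_1)\xi\big)=(V+\dv V)\dv\xi$. With \eqref{comm} and $X\xi=\Lin(\QQ\xi,\dv\xi,\xi)$, this gives
\[
\DD(V+m_1)=(V+m_2)\DD+\mathcal R .
\]
The operator $\mathcal R$ has order zero if $V=Z_i$, and is a combination of $1,V_1,\dots,V_m$ if $V=V_k$. Its coefficients and $m_2$ are bounded in $C^\infty$, uniformly in $\eps$ and $\nu$. In the row and column of $m_2$ belonging to $\eps^{-1}\dv$, the diagonal entry is $\dv V$, the rest of the row is zero, and the rest of the column is $O(\eps)$. Taking adjoints,
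\[
\DD^*(V+\dv V-m_2^{\mathrm T})=(V+\dv V-m_1^{\mathrm T})\DD^*+\mathcal R^* .
\]
Hence there are operators $\tilde V,\tilde V'$, equal to $V$ plus matrices, such that $\mathcal L\tilde V-\tilde V'\mathcal L$ has the same form as $\mathcal R$. The operator $\tilde V$ preserves the boundary condition. The letter $\p_t$ needs no modification.

For a word $W$ let $\tilde W,\tilde W'$ be the corresponding products, and set
\[
E_k(t)=\sum_{\mathrm{length}(W)\le k}\wt(W)^{-2}\int_\Om A\tilde WU\cdot\tilde WU .
\]
Apply $\tilde W'$ to \eqref{sym}, with $W$ of length at most $k$. The terms coming from $\mathcal R$, $\mathcal R^*$ and $\Lin(U)$ are $O(\wt(W)E_k^{1/2})$ in $L^2(\Om)$. The commutator with $A\p_t$ consists of bounded multiples of $(W_1A)\,W_2\p_tU$, where $W_1,W_2$ are disjoint subwords and $W_2\ne W$. If $W_1$ is empty, then $\wt(W_2\p_t)\le\wt(W)$. Otherwise $|W_1A|\lesssim\wt(W_1)/\ka$, because the first derivatives of $A$ are coefficients. So these terms obey the same bound.

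\textbf{Step 3: The singular source.} The only source term with a factor $\eps^{-1}$ is $-\eps^{-1}\p_tg_W\,\mathbf e$. Here $g_W$ is obtained from $g-\bar g$ by applying operators $\p_t$ and $V+\dv V$, so it has mean zero. Let $\mathcal B$ be a bounded right inverse of the divergence from mean-zero $L^2(\Om)$ to $H^1_0(\Om)$ \cite[Theorem III.3.1]{Galdi}. Subtract $\p_t\mathcal Bg_W$ from the second component of $\tilde WU$. This removes the singular term and creates sources bounded by $\|\p_tg_W\|_{L^2}+\|\p_t^2g_W\|_{L^2}\lesssim\ka^2\wt(W)$. The energy identity and Gr\"onwall's inequality now give $E_k\lesssim\ka^4$.

\textbf{Step 4: The pressure.} Apply $W$ to the first equation of \eqref{L} and commute the Cartesian derivatives to the left. This gives $\|\nab W\varpi\|_{L^2_tH^{-1}}\lesssim\ka^3\wt(W)$. By duality with $\mathcal B$, the same bound holds for $W\varpi-\overline{W\varpi}$ in $L^2$. We bound the mean by induction on the length of $W$. If $W$ contains a spatial letter, write $W=VW'$ with $V$ spatial and use $\int VW'\varpi=-\int(\dv V)W'\varpi$. If $W=\p_t^k$, differentiate the identity $\overline{a\varpi+\Lin(\xi)}=\bar g$ and use $a\ge c_0$.
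\end{proof}

Let $\nu\to0$ along a subsequence. The weak limit solves \eqref{L} and satisfies the bounds of Lemma \ref{lem energy}. The cutoff $\chi_1$ may be replaced by one with arbitrarily small support, at the price of larger constants. Hence all tangential derivatives are locally in $L^2$ away from $\Gamma$. Also, the identity $\int(X\xi\cdot\psi+\xi\cdot X\psi)=0$ for $\psi\in C^\infty(\bar\Om)$ passes to the limit. It says that $\xi=0$ on $\Sigma\setminus\Gamma$.

\subsection{Reduction of normal derivatives away from $\Gamma$}\label{sect local}

Take any chart $(x,y,z)$ in which $X=c\p_x$ with $c>0$, and let $\jmath\,dx\,dy\,dz$ be the volume element. We make the following replacements and keep the same letters:
\begin{itemize}
\item $\xi$ by $c\jmath$ times its contravariant components, and $b:=\QQ\xi$ by $\jmath$ times its contravariant components;
\item $\beta$ by its covariant components, and $\varpi$ by $\varpi/c$.
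\end{itemize}
Let $\Pi=\varpi+\beta_1$. From here on $\nab$ and $\dv$ refer to the coordinates $(x,y,z)$. Then \eqref{L} becomes
\begin{equation}\label{loc}
\begin{aligned}
&b=\p_x\xi-e_1\dv\xi=M\beta,\qquad \dv b=0,\qquad \dv\xi=-\eps^2a\varpi+\Lin(\xi)+h,\\
&G\p_t^2\xi+\nab\Pi-\p_x\beta=\Lin(\xi,\p_t\xi,\beta,\varpi)+h .
\end{aligned}
\end{equation}
The new $G,M,a$ are again symmetric and positive. The letter $h$ denotes terms $\Lin(f,g,\bar g)$.

Near a point of $\Sigma\setminus\Gamma$ choose the chart so that $\Sigma=\{x=0\}$. Equations \eqref{loc} express $\p_x\xi$, $\p_x\varpi$, $\p_x\beta_2$, $\p_x\beta_3$ and $\p_xb_1$ through tangential derivatives. Since $M_{11}>0$, we get for $\mathcal U=(\xi,\beta,\varpi)$
\[
\p_x\mathcal U=\Lin(\mathcal U,\p_t\mathcal U,\p_t^2\mathcal U,\p_y\mathcal U,\p_z\mathcal U)+h .
\]
Each derivative on the right has weight at most $\theta$. Given a product of $Z_i$'s and coordinate derivatives, commute one $\p_x$ to the right end and substitute this identity. We use induction on the number of spatial factors, and then on the number of factors $\p_x$. It shows that the solution is smooth away from $\Gamma$ and that, in the original variables,
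\begin{equation}\label{outer}
\|\p^\gamma Z^\alpha\mathcal U\|_{L^2([0,T_0]\times(\Om\setminus\NN_2))}\lesssim\ka^{3+|\alpha|}\theta^{|\gamma|}
\end{equation}
for all spatial derivatives $\p^\gamma$.

\subsection{Regularity at the tangency curve}

\subsubsection{Splitting of the system}
Use the chart of Section \ref{sect norms}, and set
\[
v=(\xi_1,\xi_3),\qquad \tau=(-\varpi,\beta_3),\qquad m=M_{12}/M_{22}.
\]
Let $\hat M=(M_{ij}-M_{i2}M_{2j}/M_{22})_{i,j\in\{1,3\}}$, which is positive definite. Solving $b=M\beta$ for $\beta_2$, $b_1$ and $b_3$ gives
\begin{equation}\label{schur}
\beta_2=\frac{b_2}{M_{22}}-m\Pi+\Lin(\tau),\qquad (b_1,b_3)=\hat M\big(\tau+(\Pi,0)\big)+\Big(m,\frac{M_{32}}{M_{22}}\Big)b_2 .
\end{equation}
With $K=\hat M+\mathrm{diag}(\eps^2a,0)$, which is uniformly positive, \eqref{loc} yields
\begin{equation}\label{ode}
\begin{aligned}
\p_xv&=K\tau+\Lin(b_2,\Pi,\xi)+h,\\
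\p_x\tau&=\big((G\p_t^2\xi)_1,\ (G\p_t^2\xi)_3+\p_z\Pi\big)+\Lin(\xi,\p_t\xi,\tau,b_2,\Pi)+h .
\end{aligned}
\end{equation}

Let $\FF$ denote any sum of a term $h$ and a linear combination of $(\xi,\tau,b_2,\Pi)$ and their $(t,z)$-derivatives of order at most two. Thus $\p_x\xi=\FF$ and $\p_x\tau=\FF$. Insert \eqref{schur} into the second component of the momentum equation and into $\dv b=0$. Since $\p_x\tau=\FF$, we get
\[
(\p_y+m\p_x)\Pi-M_{22}^{-1}\p_xb_2=\FF,\qquad(\p_y+m\p_x)b_2+\hat M_{11}\p_x\Pi=\FF .
\]
Define
\[
\mu_0=m-i\big(\hat M_{11}/M_{22}\big)^{1/2},\qquad \vartheta=1-2x\mu_0\neq0,\qquad \zeta=\vartheta\big(b_2+i(\hat M_{11}M_{22})^{1/2}\Pi\big).
\]
The two equations combine into
\begin{equation}\label{ell}
\p_y\zeta+\mu_0\p_x\zeta=\FF,\qquad\text{or equivalently}\qquad L\zeta:=\p_y\zeta+\mu\TT\zeta=\FF,
\end{equation}
where $\mu=\mu_0/\vartheta$ has $\im\mu=\im\mu_0/|\vartheta|^2\le-c<0$.

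On $\Sigma\setminus\Gamma$ we have $\xi=\p_z\xi=\TT\xi=0$. Hence $b_1=-\p_y\xi_2$ and $b_2=\p_x\xi_2=2xb_1$ there. By \eqref{schur}, this means
\begin{equation}\label{bc}
\re\zeta=x\,\mathbf k\cdot\tau\quad\text{on }\Sigma\setminus\Gamma
\end{equation}
for a coefficient $\mathbf k$.

We now replace $\mathbf U=(\xi,\tau,\zeta)$ by $\chi_3\mathbf U$. The only new term is a multiple of $\chi_3'\zeta$ in \eqref{ell}. We include it in $h$, and it is controlled by \eqref{outer}.

\subsubsection{The gain of one derivative}
Write $f\in\GG^s$ if
\begin{equation}\label{Gs}
\|Z^\alpha f\|_k\lesssim\ka^{3+|\alpha|}\theta^k
\end{equation}
for all $\alpha$ and all $k\le s$. Write $f\in\GG^{s+1}_\alpha$ if, in addition, \eqref{Gs} holds for $k=s+1$ and all multi-indices $\alpha'\le\alpha$. By \eqref{prod} and Lemma \ref{lem av}(1), multiplication by coefficients and line averaging preserve these classes. We know that $\mathbf U\in\GG^0$, and that $h\in\GG^s$ for every $s$.

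\begin{lem}\label{lem gain}
If $\mathbf U\in\GG^s$, then $\mathbf U\in\GG^{s+1}$.
\end{lem}

\begin{proof}
Put $\Lambda_\alpha=\ka^{3+|\alpha|}\theta^{s+1}$. Since $\theta=\ka^3$, the hypothesis gives
\begin{equation}\label{Fbound}
\|Z^\alpha\FF\|_s+\|Z_1Z^\alpha\FF\|_s\lesssim\Lambda_\alpha .
\end{equation}
We repeatedly use the relations $\p_xZ_1=(Z_1+1)\p_x$, $\TT Z_1=(Z_1+1)\TT$ and $\p_yZ_1=(Z_1+2)\p_y$ on $\NN_4$.

\textbf{Step 1: The transport equations.} Since $\p_x(\xi,\tau)=\FF$, Lemma \ref{lem av}(2),(3) and \eqref{Fbound} give
\begin{equation}\label{step1}
\xi-\av\xi,\quad\tau-\av\tau,\quad x\xi,\quad x\tau\ \in\GG^{s+1}.
\end{equation}
We now prove $\mathbf U\in\GG^{s+1}_\alpha$ by induction on $|\alpha|$. So assume it for all $\alpha'<\alpha$, meaning $\alpha'\le\alpha$ and $\alpha'\ne\alpha$.

\textbf{Step 2: The boundary values of $\zeta$.} Commuting $Z^\alpha$ with \eqref{ell} produces terms $Z^{\alpha'}\FF$ with $\alpha'\le\alpha$. It also produces terms $(Z^{\alpha''}\mu)\TT Z^{\alpha'}\zeta$ with $\alpha'<\alpha$ and $\alpha'+\alpha''\le\alpha$, which are controlled by the induction on $\alpha$. Commuting further with $\TT^i$ produces terms $(\TT^k\mu)\TT^{i+1-k}Z^\alpha\zeta$ with $k\ge1$. Therefore
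\begin{equation}\label{Lz}
\|LZ^\alpha\zeta\|_s+\sum_{i\le s}\|L\TT^iZ^\alpha\zeta\|_0\lesssim\Lambda_\alpha .
\end{equation}
By \eqref{step1} and Lemma \ref{lem av}(4), $|Z^\alpha(x\,\mathbf k\cdot\tau)|_s\lesssim\Lambda_\alpha$. For almost every $(t,z)$, the function $Z^\alpha\zeta$ has a trace in $H^{-1/2}_x$ by Lemma \ref{lem ell}. By \eqref{bc}, the real part of this trace equals $Z^\alpha(x\,\mathbf k\cdot\tau)$ for $x\neq0$. The equality holds on the whole line, because no nonzero element of $H^{-1/2}(\mathbb R)$ is supported at a point. Apply Lemma \ref{lem ell}(1) to $\TT^iZ^\alpha\zeta$ for $i\le s$ and integrate in $(t,z)$. We obtain
\begin{equation}\label{trace}
|Z^\alpha\zeta|_s\lesssim\Lambda_\alpha .
\end{equation}

\textbf{Step 3: Line averages of $\zeta$.} Let $k$ be a coefficient whose first derivatives are also coefficients. Then $\p_y(k\zeta)+\p_x(\mu_0k\zeta)=\FF$. Integrate this over $\{x^2<y<\ell^2\}$ with $\ell$ fixed. The vertex contributes nothing: cutting off a disc of radius $d$ about it causes an error bounded by the $L^2$ norm of $\zeta$ on that disc. The result is
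\begin{equation}\label{flux}
\av{k\zeta}=\av{F},\qquad F(t,x,z)=\big(\vartheta k\zeta+2x^2\av\FF\big)\big|_{y=x^2}.
\end{equation}
We claim that $|Z^{\alpha'}F|_s\lesssim\Lambda_{\alpha'}$ for $\alpha'\le\alpha$. For the first term of $F$, use \eqref{trace} when all $x$-derivatives fall on $\zeta$, and Lemma \ref{lem av}(4) otherwise. For the second, use \eqref{Fbound}, $\p_x\av\FF=0$ and Lemma \ref{lem av}(1),(3),(4). Lemma \ref{lem av}(5) now gives
\begin{equation}\label{step3}
\av{k\zeta}\in\GG^{s+1}_\alpha .
\end{equation}

\textbf{Step 4: The constants of integration.} Since $\xi$ vanishes at both ends of each field line,
\[
\av\xi=-\av{x\p_x\xi},\qquad\av{\p_xv}=0 .
\]
We have $\p_x\xi=\Lin(\xi,\tau)+\re(k\zeta)+h$, with $k$ as in Step 3. So the first identity, \eqref{step1} and \eqref{step3} give $\xi\in\GG^{s+1}_\alpha$. By \eqref{ode}, the second identity reads
\[
\av K\av\tau=-\big\langle K(\tau-\av\tau)+\re(k\zeta)+\Lin(\xi)+h\big\rangle ,
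\]
with another such $k$. The right side lies in $\GG_\alpha^{s+1}$. The matrix $\av K$ is uniformly positive, and by Lemma \ref{lem av}(1) its inverse satisfies the bounds of a coefficient on $\NN_4$. Hence $\tau\in\GG^{s+1}_\alpha$.

\textbf{Step 5: The elliptic equation.} Let $\zeta'=Z^\alpha(\zeta-x\,\mathbf k\cdot\tau)$. Its trace has zero real part. The operators $x\p_y$ and $\TT$ count as one derivative in \eqref{norm}, so Step 4 and \eqref{Lz} give $\|L\zeta'\|_s\lesssim\Lambda_\alpha$. Lemma \ref{lem ell}(2), applied to $\TT^i\zeta'$ for $i\le s$, yields $\|\TT^{i+1}\zeta'\|_0\lesssim\Lambda_\alpha$.

It remains to bound $\ell^{\,l}\TT^i\p_y^j\zeta'$ for $j\ge1$, $l\le j$ and $i+2j-l\le s+1$. Put $l'=\min(l,j-1)$ and substitute $\p_y\zeta'=L\zeta'-\mu\TT\zeta'$. The operator $\ell^{\,l'}\TT^i\p_y^{j-1}$ occurs in the norm $\|\cdot\|_s$. Hence the term with $L\zeta'$, and all terms in which $\mu$ is differentiated, are $O(\Lambda_\alpha)$. The remaining term is $\mu\,\ell^{\,l'}\TT^{i+1}\p_y^{j-1}\zeta'$, which is controlled by induction on $j$. Thus $\zeta\in\GG^{s+1}_\alpha$, and the induction on $\alpha$ is complete.
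\end{proof}

\subsection{Closing the uniform estimates}\label{sect close}

By Lemma \ref{lem gain}, $\mathbf U\in\GG^s$ for all $s$. In particular the solution is smooth up to $\Gamma$. To bound $\ell^{\,l}\p_x^i\p_y^jZ^\alpha\mathbf U$ pointwise, lower $l$ to an even integer, which costs at most one factor $\theta$. Then apply the embedding $H^3\subset L^\infty$ in the four variables $(t,x,y,z)$, which costs at most $\theta^6$. The total factor is $\ka^3\theta^7=\ka^{24}$. Outside $\NN_2$ we use \eqref{outer} in the same way. This proves Proposition \ref{prop lin} for $\eps>0$. For $\eps=0$, keep the coefficients fixed, let the parameter $\eps$ in \eqref{L} tend to zero, and apply the Arzel\`a--Ascoli theorem.\qed

\section{Existence and the limit to the incompressible system}\label{sect NM}

We use a Nash--Moser iteration in which the coefficients and the residual are smoothed, as in \cite{Ho}. All constants in this section are uniform over the family in Theorem \ref{thm1}(2). Part (1) is the case of a family with one member.

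\subsection{The approximate solution}
Compose the formal solution with its formal flow. All Taylor coefficients of $u$ vanish on $\Sigma$, hence so do those of $\eta-\mathrm{id}$. When $\eps=0$ we subtract a series in $t$ from $\pi$ so that $\bar H=0$ formally. For $\eps>0$ this holds automatically. Borel's lemma then gives $Y^a=(\eta^a,\pi^a)$, bounded in $C^\infty$, such that $\eta^a=\mathrm{id}$ on $\Sigma$ and $\Phi(Y^a)$ is causal. Fix $T_0$ so that on $[0,T_0]$ we have $|\nab\eta^a-I|\le\frac14$ and $1+\eps^2\pi^a$ is bounded below.

Let $\chi$ equal $1$ on $[0,1]$ and have compact support. For $T\le T_0$ and causal $w$ that is small in $C^2$, set
\[
\Psi(w)=\Phi(Y^a+w)-(1-\chi(t/T))\Phi(Y^a).
\]
This function is causal. The second term is bounded in $C^\infty$ uniformly in $T$, and $\|\Psi(0)\|_{L^\infty}\to0$ as $T\to0$. It suffices to solve $\Psi(w)=0$ on $[0,T_0]$, with the $\eta$-component of $w$ vanishing on $\Sigma$.

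\subsection{The iteration}
Let $\ka_n=\ka_0^{(3/2)^n}$ for $n\ge-1$, and let $\SM_n=\SM_{\ka_n}$ be the smoothing operators of Lemma \ref{lem smooth}. Starting from $w_0=0$, define
\[
\Psi'(\SM_nw_n)\dot w_n=-\SM_n\Psi(w_n),\qquad w_{n+1}=w_n+\dot w_n,\qquad r_n=\|\Psi(w_n)\|_{L^\infty}.
\]
Here $\dot w_n$ is given by Lemma \ref{lem linearize} and Proposition \ref{prop lin}. Neither result requires $\SM_nw_n$ to satisfy a boundary condition. The $\eta$-component of $\dot w_n$ vanishes on $\Sigma$.

We take $\ka_0$ large, and then $T$ so small that $r_0\le\ka_0^{-300}$. We claim that
\begin{equation}\label{ind}
r_n\le\ka_n^{-300},\qquad[\dot w_n]_{k,\ka_n}\le C_k\ka_n^{24}r_n\quad\text{for all }k,
\end{equation}
with $C_k$ independent of $n$ and $\ka_0$.

Suppose that \eqref{ind} holds for the indices below $n$, and that $r_n\le\ka_n^{-300}$. By \eqref{basic},
\[
\|w_n\|_{C^{36}}\lesssim\sum_{j<n}\ka_j^{-60},
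\]
which is small if $\ka_0$ is large. By Lemma \ref{lem smooth}(3), $\SM_nw_n$ is small in $C^2$, and its derivatives of order at most four have bounded norms $[\,\cdot\,]_{k,\ka_n}$. These bounds use only $\|w_n\|_{C^{36}}\le1$, so they do not involve the constants $C_k$. By Lemma \ref{lem smooth}(1), $[\SM_n\Psi(w_n)]_{k,\ka_n}\lesssim r_n$. Proposition \ref{prop lin} and linearity give the second estimate in \eqref{ind}.

Summing that estimate over $j<n$ shows that $[w_n]_{k,\ka_{n-1}}$ and $[\Psi(w_n)]_{k,\ka_{n-1}}$ are bounded for every $k$. We have
\[
\Psi(w_{n+1})=(1-\SM_n)\Psi(w_n)+\big(\Psi'(w_n)-\Psi'(\SM_nw_n)\big)\dot w_n+O\big(\|\dot w_n\|_{C^2}^2\big).
\]
Lemma \ref{lem smooth}(2) controls the first two terms, and $\|\dot w_n\|_{C^2}\lesssim\ka_n^{36}r_n$. Hence, for every $m$,
\begin{equation}\label{rec}
r_{n+1}\le C_m'\ka_n^{-m}+C\ka_n^{72}r_n^2 .
\end{equation}
Taking $m=600$ gives $r_{n+1}\le\ka_n^{-450}=\ka_{n+1}^{-300}$ for large $\ka_0$. This proves the claim.

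Moreover, if $r_n\lesssim\ka_n^{-q}$ for some $q\ge300$, then \eqref{rec} gives $r_{n+1}\lesssim\ka_n^{-7q/4}=\ka_{n+1}^{-7q/6}$. So $r_n$ decays faster than every power of $\ka_n$. By \eqref{ind} and \eqref{basic}, $w_n$ converges in $C^\infty$, with uniform bounds, to a solution $w$ of $\Psi(w)=0$.

Thus $Y=Y^a+w$ solves $\Phi(Y)=0$ on $[0,T]$, with $\eta=\mathrm{id}$ on $\Sigma$ and $|\nab\eta-I|\le\frac12$. Extended by the identity, $\eta(t)$ is a bi-Lipschitz map of $\mathbb R^3$ that fixes the complement of $\Om$. It is therefore a diffeomorphism of $\bar\Om$. Composing $(\p_t\eta,\pi,J^{-1}X\eta,S_0)$ with $\eta^{-1}$ gives the solution of \eqref{MHD}--\eqref{wall}. Theorem \ref{thm1} follows.\qed

\subsection{The low Mach number limit}
The solutions are bounded in $C^\infty([0,T]\times\bar\Om)$, so every sequence $\eps\to0$ has a subsequence that converges in this space. The limit solves \eqref{MHD} with $\eps=0$, has $u=0$ on $\Sigma$, and takes the limiting initial values. By \eqref{uniq}, its components $(u,B,S,\nab\pi)$ do not depend on the subsequence. This proves Theorem \ref{thm2}.\qed

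\section{Ill-posedness at a bald patch}\label{sect ill}

Fix $\eps>0$. Let $\mathfrak F_n$ be the set of $\mathbf v\in\mathfrak F$ for which there is a solution on $[0,1/n]$ with $p\ge1/n$ and with $W^{30,\infty}$ norm at most $n$. Each $\mathfrak F_n$ is closed, by the Arzel\`a--Ascoli theorem. By Baire's theorem, it suffices to show that $\mathfrak F_n$ has empty interior. Suppose instead that it contains $\mathbf v_*+\mathbf v$ for all $\mathbf v\in\mathfrak F$ that are small in $C^m$. Let $Y_*$ be the Lagrangian solution corresponding to $\mathbf v_*$.

\subsection{A concentrated perturbation}
By Lemma \ref{lem chart}, near the bald patch there is a chart with $\phi=y+x^2$ and $X=c\p_x$. The surface $\{y=0\}$ lies in $\bar\Om$ and touches the wall along $x=0$. In this chart $B_0\cdot n\neq0$ on $\Sigma$ for $x\ne0$. So all our solutions satisfy $\eta=\mathrm{id}$ on this part of $\Sigma$.

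Let $\mathbf a(x,z)\in\mathbb R^2$ be smooth, with compact support in the chart and in $\{x\ne0\}$. Let $\psi\in C_c^\infty(\mathbb R)$ with $\psi(0)=1$. For small $d>0$ put $\lambda=d^{\,m+1}$. Let $\mathbf v_d$ be the vector field whose components, normalized like those of $\xi$ in Section \ref{sect local}, are
\[
\lambda\,\psi(y/d)\,(\mathbf a_1,0,\mathbf a_2).
\]
It has compact support in $\Om$, and $\|\mathbf v_d\|_{C^m}\lesssim d$. Let $Y_d$ be the solution corresponding to $\mathbf v_*+\mathbf v_d$.

By \eqref{uniq}, the differences of the flows, velocities, pressures and magnetic fields are $O(\lambda d^{1/2})$ in $L^\infty_tL^2$. Interpolation with the $W^{30,\infty}$ bound gives $\|Y_d-Y_*\|_{C^2}\lesssim\lambda^{3/4}$. Both solutions satisfy $\Phi_1=0$ and $J-1+\eps^2H=0$. Hence $\dot Y=(Y_d-Y_*)/\lambda$ solves these equations linearized at $Y_*$, up to errors $O(\lambda^{1/2})$ in $L^\infty$. The calculations leading to \eqref{loc} and \eqref{ode} are local and do not use \eqref{H}. So those equations hold with $|h|\lesssim\lambda^{1/2}$. Using \eqref{Bdot} for $\beta$, we also have
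\begin{equation}\label{small}
\|(\xi,\p_t\xi,\beta,\varpi)\|_{L^\infty_tL^2}\lesssim d^{1/2},\qquad\|(\xi,\p_t\xi,\beta,\varpi)\|_{L^\infty}\lesssim\lambda^{-1}.
\end{equation}

\subsection{The fast components vanish on the touching surface}
Let $O=\{y=0,\ 0\le t\le T\}$, with $T\le1/n$ small. Let $e$ be one of $\xi_2$, $b_2$, $\Pi$. We claim that
\begin{equation}\label{fast}
\int_Oe\,\varphi\to0\qquad\text{as }d\to0
\end{equation}
for every $\varphi$ that is supported in the chart, vanishes near $t=T$, and is $C^1$ up to $x=0$ from each side.

By \eqref{loc},
\[
\p_y\xi_2=-b_1-\p_z\xi_3,\qquad\p_yb_2=-\p_xb_1-\p_zb_3,\qquad\p_y\Pi=\p_x\beta_2-\p_t(G\p_t\xi)_2+\Lin(\xi,\p_t\xi,\beta,\varpi)+h .
\]
Extend $\varphi$ to a function $\tilde\varphi$ on $y\ge0$ by smoothing its jump over the strip $|x|\le y+\lambda^2$ and cutting off in $y$. Then $\tilde\varphi$ is bounded, $\|\tilde\varphi\|_{H^1}\lesssim|\log\lambda|^{1/2}$, and $\tilde\varphi=\varphi$ on $O$ outside $|x|\le\lambda^2$. Write $\int_Oe\tilde\varphi=-\int_{y>0}\p_y(e\tilde\varphi)$ and integrate by parts in $(t,x,z)$. By \eqref{small},
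\[
\Big|\int_Oe\,\varphi\Big|\lesssim d^{1/2}|\log\lambda|^{1/2}+\lambda^2\lambda^{-1}\to0 .
\]

\subsection{An overdetermined wave equation}
Restrict \eqref{ode} to $O$ and eliminate $\tau$. For $v=(\xi_1,\xi_3)$ this gives
\[
\mathcal Pv:=G'\p_t^2v-\p_x(K^{-1}\p_xv)+\Lin(v,\p_tv,\p_xv)=R,
\]
where $G'=(G_{ij})_{i,j\in\{1,3\}}$ is positive definite. The operator $\mathcal P$ is a one-dimensional wave operator with parameter $z$, and it does not depend on $d$. The right side has the form
\[
R=\p_x\Lin(\xi_2,b_2,\Pi,h)+\Lin(\xi_2,\p_t\xi_2,\p_t^2\xi_2,b_2,\Pi,\p_z\Pi,h).
\]
At $t=0$ we have $v=0$, $\p_tv=\mathbf a$ and $\xi_2=\p_t\xi_2=0$. The wall imposes the additional condition $v|_{x=0}=0$.

Let $g(t,z)\in\mathbb R^2$ be smooth, with compact support in $0<t<T$ and in a small interval around $z=0$. Let $\varphi$ solve $\mathcal P^*\varphi=g\,\delta_{x=0}$ backward in time, with $\varphi=0$ near $t=T$. By finite speed of propagation, $\varphi$ is supported in the chart. Energy estimates put $\varphi$ and its $(t,z)$-derivatives of order up to ten in $L^\infty_tL^2_zH^1_x$. The equation then shows that $\varphi$ is continuous, and $C^3$ up to $x=0$ from each side. Green's formula gives
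\begin{equation}\label{green}
\int g\cdot v|_{x=0}\,dt\,dz=\int_O\mathcal Pv\cdot\varphi+\int(G'\p_tv\cdot\varphi)|_{t=0}\,dx\,dz .
\end{equation}
The left side is zero. In $\int_OR\cdot\varphi$ move all derivatives onto $\varphi$. No boundary terms appear, and \eqref{fast} shows that the integral tends to zero. Hence $\int(G'\mathbf a\cdot\varphi)|_{t=0}=0$. Since $\mathbf a$ is arbitrary in $\{x\neq0\}$, we conclude that $\varphi|_{t=0}=0$ for every $g$.

Now let $v^0$ solve $\mathcal Pv^0=0$ with $v^0|_{t=0}=0$ and with a smooth initial velocity that is nonzero at $x=z=0$. Formula \eqref{green} applies to $v^0$, and its right side vanishes for every $g$. So $v^0=0$ at $x=z=0$ for $0<t<T$. This contradicts $\p_tv^0\ne0$ at $t=x=z=0$, and proves Theorem \ref{thm3}.\qed

\appendix
\section{Preliminary lemmas}

\begin{lem}[Field-aligned coordinates]\label{lem chart}
Under \eqref{H}, the coordinates of Section \ref{sect norms} exist. Near a bald patch there are coordinates with $\phi=y+x^2$ and $X=c\p_x$, $c>0$.
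\end{lem}

\begin{proof}
Extend $B_0$ smoothly beyond $\bar\Om$. Where $X^2\phi\ne0$, the set $\{X\phi=0\}$ is a surface transversal to $X$. The restriction of $\phi$ to this surface has nonzero differential along $\Gamma$, since $d\phi\neq0$ and $X\phi=0$ there. So $\Gamma$ is a smooth curve, and under \eqref{H} it is compact. On the surface use $y=\phi$ and a coordinate $z$ along $\Gamma$. Extend both as constants along $X$, and let $s$ be the flow time from the surface. Taylor's formula gives $\phi=y\mp s^2k(s,y,z)$ with $k>0$, the upper sign corresponding to $X^2\phi<0$. Take $x=s\sqrt k$.
\end{proof}

\begin{lem}[Averages along field lines]\label{lem av}
Let $f$ be smooth on $\NN_4\setminus\Gamma$ in (1)--(4). Each inequality holds whenever its right side is finite.
\begin{enumerate}
\item $\|\av f\|_s\lesssim\|f\|_s$, and likewise with supremum norms on $\NN_4$.
\item $\|f-\av f\|_{s+1}\lesssim\|\p_xf\|_s+\|\p_xZ_1f\|_s$.
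\item $\|xf\|_{s+1}\lesssim\|f\|_s+\|Z_1f\|_s+\|\p_xf\|_s$.
\item $|f|_s\lesssim\|f\|_{s+1}$ if $f$ vanishes near $y=4y_0$.
\item $\|\av F\|_{s+1}\lesssim|F|_s$ if $F$ does not depend on $y$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $I_kf=\frac12\int_{-1}^1f(\sigma\ell,y)(1-\sigma^2)^k\,d\sigma$, so that $I_0f=\av f$. One integration by parts gives $\p_yI_k=I_k\p_y+\frac1{4(k+1)}I_{k+1}\p_x^2$. Therefore
\begin{equation}\label{Ik}
\p_y^j\av f=\av{\p_y^jf}+\sum_{k=1}^jc_{jk}I_k\p_x^{2k}\p_y^{j-k}f .
\end{equation}
Let $l\le j$. In the $k$-th term integrate by parts $q=\min(k,l)$ times. There are no boundary terms, and
\[
|\ell^{\,l}I_k\p_x^{2k}\p_y^{j-k}f|\lesssim\av{|\ell^{\,l-q}\p_x^{2k-q}\p_y^{j-k}f|}.
\]
The operator on the right occurs in $\|\cdot\|_{2j-l}$ and contains a factor $\p_x$. This proves (1).

For (2), only the derivatives $\ell^{\,l}\p_y^j$ with $2j-l\le s+1$ need attention. We have just bounded the sum in \eqref{Ik} by $\|\p_xf\|_s$. Poincar\'e's inequality on each line bounds $\ell^{\,l}(\p_y^jf-\av{\p_y^jf})$ in $L^2$ by $\ell^{\,l+1}\p_y^j\p_xf$. This is controlled by $\|\p_xf\|_s$ unless $l=j=s+1$. In that case write
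\begin{equation}\label{top}
2\ell^{\,s+1}\p_y^{s+1}f=\ell^{\,s-1}Z_1\p_y^sf-\ell^{\,s-1}x\,\p_y^s\p_xf .
\end{equation}
Apply Poincar\'e's inequality to the first term, and $|x|\le\ell$ to the second.

For (3), derivatives containing $\p_x$ are controlled through $\p_x(xf)=f+x\p_xf$. The others are bounded by $|\ell^{\,l+1}\p_y^jf|$. This is controlled by $\|f\|_s$ unless $l=j=s+1$, and then we use \eqref{top}.

For (4), the translates $f(x,y+d)$ are smooth up to $\Gamma$. They converge to $f$ in $\|\cdot\|_{s+1}$ as $d\downarrow0$, because the weights increase with $y$. So we may assume that $f$ is smooth. The field $\ell^{-2}Z_1$ is tangent to the boundary and has divergence $\ell^{-2}$. Integration by parts gives $\|f/\ell\|_0\le2\|\ell^{-1}Z_1f\|_0\lesssim\|f\|_1$. Hence
\[
|f|_0^2=-\int\p_y|f|^2\le2\|f/\ell\|_0\|\ell\p_yf\|_0\lesssim\|f\|_1^2 .
\]
Apply this to $\TT^if$ for $i\le s$.

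For (5), we may assume that $F$ is smooth. The undifferentiated term is bounded by $|F|_0$. For $j\ge1$, \eqref{Ik} gives $\p_y^j\av F=c_{jj}I_j\p_x^{2j}F$. Integrate by parts $l+1$ times and put $q=2j-l-1\le s$. Then
\[
|\ell^{\,l}\p_y^j\av F|\lesssim\ell^{-1}\big(\av{|\p_x^qF|}+|\p_x^qF(\ell)|+|\p_x^qF(-\ell)|\big).
\]
For functions of $y$ alone, the area element $dx\,dy$ is $4\ell^2d\ell$. The one-dimensional Hardy inequality finishes the proof.
\end{proof}

\begin{lem}[Rellich and elliptic estimates]\label{lem ell}
On $D=\{y>x^2\}\subset\mathbb R^2$ let $L=\p_y+\mu\TT$, where $\mu$ is bounded in $C^1$ and $\im\mu\le-c<0$. Let $f\in L^2(D)$ have bounded support, and let $Lf\in L^2(D)$. Then $f$ has a trace $f_\Sigma\in H^{-1/2}(\mathbb R_x)$, and:
\begin{enumerate}
\item $\|f_\Sigma\|_{L^2}\lesssim\|\re f_\Sigma\|_{L^2}+\|f\|_{L^2}+\|Lf\|_{L^2}$ whenever $\re f_\Sigma\in L^2$;
\item if $\re f_\Sigma=0$, then $f\in H^1(D)$ and $\|\nab f\|_{L^2}\lesssim\|Lf\|_{L^2}$.
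\end{enumerate}
\end{lem}

\begin{proof}
In the coordinates $(x,y-x^2)$, $D$ is a half-plane and $\TT,\p_y$ are the coordinate fields. The trace exists because $\p_yf\in L^2(\mathbb R_+;H^{-1}_x)$. By mollification in $x$ and Friedrichs' lemma, it suffices to prove the inequalities for $f\in H^1$. We have
\[
-\int f_\Sigma^2\,dx=\int_D\big(2fLf+(\TT\mu)f^2\big),
\]
and the real part of this identity gives (1). Next, with $\mu=\mu_1+i\mu_2$ and $f^*$ the complex conjugate of $f$,
\[
|Lf|^2=|\p_yf+\mu_1\TT f|^2+\mu_2^2|\TT f|^2+2\mu_2\im(\p_yf\,\TT f^*).
\]
Divide by $|\mu_2|$ and integrate. The last term becomes a constant times the Jacobian of $(\re f,\im f)$. Its integral vanishes because $\re f\in H_0^1$. This gives (2).
\end{proof}

\begin{lem}[Smoothing operators]\label{lem smooth}
For large $\ka$ there are linear operators $\SM_\ka$ on causal functions with the following properties.
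\begin{enumerate}
\item $[\SM_\ka f]_{n,\ka}\le C_n\|f\|_{L^\infty}$.
\item For all $k,m$ there is $n$ such that $\|f-\SM_\ka f\|_{C^k}\le C_{k,m}\ka^{-m}[f]_{n,\ka^{2/3}}$.
\item $[\p^\gamma\SM_\ka f]_{n,\ka}\le C_n\|f\|_{C^{36}}$ for space-time derivatives of order $|\gamma|\le4$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a Schwartz function $\psi$ supported in $[0,\infty)$, with integral one and all higher moments zero. One is obtained by multiplicative convolution of the kernel in \cite[Chapter VI, \S3]{Stein} with a bump function. Cut it off smoothly at $s\sim\ka^{1/10}$. The resulting $\psi_\ka$ has the same moments up to $O(\ka^{-\infty})$. By \emph{averaging at scale $d$} in coordinates $\mathbf w\in\mathbb R^3$ we mean
\[
f\mapsto\int f(\mathbf w+d\mathbf s)\,\psi_\ka(s_1)\psi_\ka(s_2)\psi_\ka(s_3)\,d\mathbf s .
\]

Define $\SM'$ by averaging at scale $\theta^{-1}$ in charts and gluing with a partition of unity. Away from $\Gamma$ use interior and half-space charts. On the support of $\chi_2$ use the coordinates $(r+x,r-x,z)$, where $r=(y+\theta^{-2})^{1/2}$. In them the domain is $\{(r+x)(r-x)\ge\theta^{-2},\ r>0\}$, which is stable under the shifts used. Since $\p_y=(2r)^{-1}\p_r$ and $r\ge\max(\ell,\theta^{-1})$, we get $\|\SM'f\|_{s,\infty}\lesssim\theta^s\|f\|_{L^\infty}$.

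Let $\SM''$ be the average at scale $\ka^{-1}$ over the commuting flows of $-Z_0,Z_1,Z_2$, and put $\SM_\ka=\SM''\SM'$. This operator preserves causality. Near $\Gamma$ the spatial flows are parabolic dilations and rotations, so for short times they are bounded on $\|\cdot\|_{s,\infty}$. The derivatives $Z^\alpha$ fall on the kernel of $\SM''$. This proves (1).

For (2), normalize $[f]_{n,\ka^{2/3}}=1$. The operator $\p_r^j$ is a combination of $r^{2i-j}\p_y^i$ with $j/2\le i\le j$, and $r\le\ell+\theta^{-2/3}$. Hence the derivatives of $f$ of order $j\le n$ in each chart are $O(\theta^{2j/3})$. Also $|Z^\alpha f|\le\ka^{2|\alpha|/3}$ for $|\alpha|\le n$. Taylor's formula gives
\[
\|f-\SM'f\|_{L^\infty}+\|f-\SM''f\|_{L^\infty}\lesssim\ka^{-n/3},
\]
and so the same bound holds for $f-\SM_\ka f$. By (1) and \eqref{basic}, the $C^{2k}$ norm of $f-\SM_\ka f$ is $O(\ka^{12k})$ when $n\ge4k$. Interpolation proves (2).

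For (3), normalize $\|f\|_{C^{36}}=1$. Let $f_1$ be the causal one-sided average of $f$ at scale $\ka^{-2/3}$ in ordinary space-time charts. Then
\[
\|f-f_1\|_{L^\infty}\lesssim\ka^{-24},\qquad\|f_1\|_{C^{36+k}}\lesssim\ka^{2k/3}.
\]
By (1) and \eqref{basic}, $[\p^\gamma\SM_\ka(f-f_1)]_{n,\ka}\lesssim1$. By \eqref{basic}, $[\p^\gamma f_1]_{n,\ka}\lesssim1$ and $[f_1]_{n,\ka^{2/3}}\lesssim1$ for every $n$. Finally, (2) shows that $\SM_\ka f_1-f_1$ is $O(\ka^{-\infty})$ in every $C^k$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Ala} T. Alazard, Incompressible limit of the nonisentropic Euler equations with the solid wall boundary conditions, \emph{Adv. Differential Equations} 10 (2005), 19--44.
\bibitem{Ali} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, \emph{Comm. Partial Differential Equations} 14 (1989), 173--230.
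\bibitem{Chen} S. Chen, Initial boundary value problems for quasilinear symmetric hyperbolic systems with characteristic boundary, \emph{Front. Math. China} 2 (2007), 87--102.
\bibitem{FR} E. Frieman, M. Rotenberg, On hydromagnetic stability of stationary equilibria, \emph{Rev. Mod. Phys.} 32 (1960), 898--902.
\bibitem{Galdi} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, 2nd ed., Springer, 2011.
\bibitem{Ho} L. H\"ormander, The boundary problems of physical geodesy, \emph{Arch. Ration. Mech. Anal.} 62 (1976), 1--52.
\bibitem{JJX} S. Jiang, Q. Ju, X. Xu, Small Alfv\'en number limit for incompressible magneto-hydrodynamics in a domain with boundaries, \emph{Sci. China Math.} 62 (2019), 2229--2248.
\bibitem{JSX} Q. Ju, S. Schochet, X. Xu, Singular limits of the equations of compressible ideal magneto-hydrodynamics in a domain with boundaries, \emph{Asymptot. Anal.} 113 (2019), 137--165.
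\bibitem{JWZ} Q. Ju, J. Wang, J. Zhang, Uniform anisotropic regularity and low Mach number limit of non-isentropic ideal MHD equations with a perfectly conducting boundary, arXiv:2412.09943.
\bibitem{KM} S. Klainerman, A. Majda, Singular limits of quasilinear hyperbolic systems with large parameters and the incompressible limit of compressible fluids, \emph{Comm. Pure Appl. Math.} 34 (1981), 481--524.
\bibitem{LW} B. C. Low, R. Wolfson, Spontaneous formation of electric current sheets and the origin of solar flares, \emph{Astrophys. J.} 324 (1988), 574--581.
\bibitem{MS} G. M\'etivier, S. Schochet, The incompressible limit of the non-isentropic Euler equations, \emph{Arch. Ration. Mech. Anal.} 158 (2001), 61--90.
\bibitem{NT} T. Nishitani, M. Takayama, Regularity of solutions to non-uniformly characteristic boundary value problems for symmetric systems, \emph{Comm. Partial Differential Equations} 25 (2000), 987--1018.
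\bibitem{OS} M. Ohno, T. Shirota, On the initial-boundary-value problem for the linearized equations of magnetohydrodynamics, \emph{Arch. Ration. Mech. Anal.} 144 (1998), 259--299.
\bibitem{Ra85} J. Rauch, Symmetric positive systems with boundary characteristic of constant multiplicity, \emph{Trans. Amer. Math. Soc.} 291 (1985), 167--187.
\bibitem{Ra94} J. Rauch, Boundary value problems with nonuniformly characteristic boundary, \emph{J. Math. Pures Appl.} 73 (1994), 347--353.
\bibitem{Sch} S. Schochet, The compressible Euler equations in a bounded domain: existence of solutions and the incompressible limit, \emph{Comm. Math. Phys.} 104 (1986), 49--75.
\bibitem{Se95} P. Secchi, Well-posedness for a mixed problem for the equations of ideal magneto-hydrodynamics, \emph{Arch. Math.} 64 (1995), 237--245.
\bibitem{Se98} P. Secchi, A symmetric positive system with nonuniformly characteristic boundary, \emph{Differential Integral Equations} 11 (1998), 605--621.
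\bibitem{Se24a} P. Secchi, The incompressible limit of the equations of compressible ideal magneto-hydrodynamics with perfectly conducting boundary, arXiv:2406.11425.
\bibitem{Se24b} P. Secchi, A note on ideal magneto-hydrodynamics with perfectly conducting boundary conditions in the quarter space, arXiv:2411.09352.
\bibitem{Stein} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.
\bibitem{TPD} V. S. Titov, E. R. Priest, P. D\'emoulin, Conditions for the appearance of ``bald patches'' at the solar surface, \emph{Astron. Astrophys.} 276 (1993), 564--570.
\bibitem{WZ} J. Wang, J. Zhang, Incompressible limit of compressible ideal MHD flows inside a perfectly conducting wall, arXiv:2308.01142.
\bibitem{Ya} T. Yanagisawa, The initial boundary value problem for the equations of ideal magneto-hydrodynamics, \emph{Hokkaido Math. J.} 16 (1987), 295--314.
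\bibitem{YM} T. Yanagisawa, A. Matsumura, The fixed boundary value problems for the equations of ideal magneto-hydrodynamics with a perfectly conducting wall condition, \emph{Comm. Math. Phys.} 136 (1991), 119--140.
\end{thebibliography}

\end{document}
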